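\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\ft{\mathfrak{t}}
\def\fg{\mathfrak{g}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fd{\mathfrak{d}}
\def\cO{\mathcal{O}}
\def\cC{\mathcal{C}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\def\cW{\mathcal{W}}
\def\red{/\!/}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}

\title[Torus quotients]{Cohomology of torus orbit spaces of coadjoint orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $\cO_\lambda$ be a coadjoint orbit of a compact simple Lie group with
maximal torus $T$. The orbit space $\cO_\lambda/T$ is the union of all the
weight varieties of $\cO_\lambda$, the singular ones included. We determine its
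rational homotopy type for every group and every orbit. It is that of a wedge of
spheres, whose dimensions have the parity of $\dim T$ and which are counted by
Tutte polynomials. We identify the homology with an explicit subspace of the
equivariant cohomology of $\cO_\lambda$, and also with the intersection
cohomology of the torus reductions of nilpotent orbits.
\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a compact connected simple Lie group with complexification $G$, and
let $T\subset K$ be a maximal torus, of dimension $r$, with Weyl group $W$. The
coadjoint orbit $M=\cO_\lambda$ through a nonzero $\lambda\in\ft^*$ is a flag
variety $G/P$. We write $n$ for its complex dimension. The moment map $\Phi$ of
the $T$ action descends to a map
$$M/T\longrightarrow \operatorname{conv}(W\lambda)$$
whose fibers are the symplectic reductions $\Phi^{-1}(\mu)/T$, the {\em weight
varieties}. For generic $\lambda$, Goldin and Mare \cite{Go-Ma} gave a
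presentation of the cohomology\footnote{All homology and cohomology groups have
rational coefficients unless other coefficients are displayed.} of the regular
fibers.

Our aim is to compute the cohomology of the space $M/T$ in which all the
reductions fit together. Goresky and MacPherson \cite{Go-Mac} explained how such
a space is glued from its fibers, and Buchstaber and Terzi\'c
\cite{Bu-Te1,Bu-Te2,Bu-Te3} raised the problem of finding its topology for
Grassmannians and flag manifolds. They showed that $Gr(2,4)/T\cong S^5$ and
$Fl_3/T\cong S^4$; see \cite{Ka-To} for a general theorem in complexity one. The
homology is also known for $Gr(2,5)$ \cite{Bu-Te2,Su1} and for quadrics
\cite{Su2}, and Ivanovi\'c and Terzi\'c \cite{Iv-Te} have studied it modulo $2$
for $Gr(2,N)$. We are not aware of a previous answer for $Gr(k,N)$ in general,
or for the full flag manifolds.

Two known results frame the problem. The first lets us treat equivariant classes
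as collections of polynomials.

\begin{theorem}[Kirwan \cite{Ki}]\label{th:kirwan}
The restriction $H_T^*(M)\to H_T^*(M^T)$ is injective.
\end{theorem}

The second solves the linear version of the problem. For a finite list $V$ of
nonzero weights, let $\rk V$ be the dimension of its span and put
$$\tau_V(q)=\sum_{I\subset V}(-1)^{\rk V-\rk I}(q-1)^{|I|-\rk I}.$$
This is the value at $(0,q)$ of the Tutte polynomial of $V$.

\begin{theorem}[Hughes--Swartz \cite{Hu-Sw}]\label{th:HS}
Let $V$ be nonempty. The quotient by $T$ of the unit sphere of the
representation with weights $V$ has reduced Poincar\'e polynomial
$t^{\rk V-1}\tau_V(t^2)$.
\end{theorem}

Let $W^P\subset W$ index the Schubert cells of $M$, and let $V_w$ be the list of
weights of the cell of $w$, that is, an inversion set of roots. Applied cell by
cell, Theorem~\ref{th:HS} gives the first page of a spectral sequence for
$H_*(M/T)$. The difficulty lies in the differentials. They do not vanish, and
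for other Hamiltonian actions with isolated fixed points the orbit space can
have essentially arbitrary homology \cite{Ay-Ch}. Our main result says that for
coadjoint orbits all contributions of cells of nonmaximal rank are cancelled,
except that of the point.

\begin{theorem}\label{th:main}
The space $\cO_\lambda/T$ has the rational homotopy type of a wedge of spheres
of dimensions $r+2m$, $m\geq1$. In particular all products of cohomology classes
of positive degree vanish. The Poincar\'e polynomial is $1+t^r\,b(t^2)$, where
$$b(q)=\sum_{w\in W^P,\ w\neq 1}(-1)^{r-\rk V_w}\,\tau_{V_w}(q).$$
\end{theorem}

We describe the homology groups themselves in two ways. In both, $T$ may be
replaced by any torus in $K$. If a circle $A\subset T$ fixes an invariant
submanifold $F$ pointwise, then $H^*_T(F)$ is a polynomial ring in one variable
over $H^*_{T/A}(F)$. We write $\deg_A$ for the degree in this variable, with
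$\deg_A0=-\infty$.

\begin{theorem}\label{th:degree}
Let $T\subset K$ be any torus of dimension $r\geq1$. Then $\tilde H_k(M/T)$ is
isomorphic to the space of all $f\in H_T^{2n-r-k}(M)$ such that
$$\deg_A f|_F\leq \codim_\C F-2$$
for every circle $A\subset T$ and every component $F$ of $M^A$.
\end{theorem}

The second description uses singular reductions in the holomorphic symplectic
sense. Identify $\fg^*$ with $\fg$, and let $\pi:T^*M\to\fg$ be the moment map
of $G$. For a nilpotent orbit $O$ in the image of $\pi$, consider the points
$e\in O\cap\ft^\perp$ whose $T_\C$-orbit is closed in $\fg$ and whose stabilizer
$T_e$ is finite. Let $X_O$ be the closure of their image in $\fg\red T_\C$. It
is empty or of dimension $\dim O-2r$. The spaces
$H^{2n-\dim O}(\pi^{-1}(e))^{T_e}$ form a local system $\cL_O$ on a dense open
subset of $X_O$. Here and below, dimensions of varieties are complex.

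\begin{theorem}\label{th:IH}
For any torus $T\subset K$ of dimension $r\geq 1$,
$$\tilde H_k(M/T)\cong\bigoplus_O IH^{\dim O-r-k}(X_O,\cL_O).$$
\end{theorem}

\noindent {\bf Remarks.}

\noindent 1. Here are some of the Poincar\'e polynomials.
$$\begin{array}{ll}
Gr(2,N)/T & 1+\sum_{0\leq 2j<N-3}t^{3N-7-4j}\\[2pt]
Gr(3,6)/T & 1+6t^7+10t^9+6t^{11}+t^{13}\\[2pt]
Fl_4/T & 1+4t^5+6t^7+t^9\\[2pt]
Fl_5/T & 1+53t^6+110t^8+86t^{10}+35t^{12}+8t^{14}+t^{16}
\end{array}$$
A generating function for all orbits of $SU(N)$ is given at the end of the
paper.

\noindent 2. The parity statement fails for products of simple groups, as
$Fl_3\times Fl_2$ shows. It also fails over $\Z$, since
$H_5(Gr(2,5)/T;\Z)=\Z/2$ \cite{Bu-Te2,Su1}. We do not determine the torsion.

\noindent 3. The proof realizes a complex computing $H_*(M/T)$ as the stalk at
the origin of a complex of semisimple perverse sheaves on $\ft^\perp\red T_\C$.
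We show that the unwanted cohomology vanishes at every other point. It is then a
skyscraper sheaf, and so it lives in a single degree, where it is easy to
compute.

\noindent 4. Several ingredients have close relatives elsewhere. For a
representation, the spaces defined by our degree bounds are the central and
internal zonotopal spaces \cite{Ho-Ro}, and Proudfoot and Webster \cite{Pr-We}
found the polynomial $\tau_V$ in the intersection cohomology of hypertoric
varieties. The degree bounds are modeled on those of \cite{Ma-Ok,HL}. The use of
the lowest perverse piece of a direct image from a quotient stack comes from the
theory of BPS sheaves \cite{Da-Me}. For quivers, this piece is described by
degree conditions in \cite{Ji-Ne1,Ji-Ne2}, and its generators are related to
intersection cohomology in \cite{DHS}.

\section{The residue complex}

From now on $T$ is any torus in $K$, of dimension $r\geq1$; the constructions of
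this section make sense for an abstract torus of any dimension. Lie algebras of
tori are taken with their rational structures, so that $H_A^*(pt)=S(\fa^*)$. We
write $P(\cdot)$ for Poincar\'e series in $t$.

If a subtorus $A\subset T$ acts trivially on a $T$-space $Z$, a splitting of $T$
gives
$$H_T^*(Z)\cong H^*_{T/A}(Z)\otimes S(\fa^*).$$
Let $\deg_A$ be the polynomial degree in the second factor. If $\deg_Af\leq k$,
let $[f]_k\in H^*_{T/A}(Z)\otimes S^k(\fa^*)$ be the part of degree $k$. Neither
depends on the splitting.

Let $Y$ be a compact $T$-space with an equivariant complex vector bundle $\nu$.
Over $Y^A$, let $\nu^A$ be the subbundle fixed by $A$, let $c_A$ be the rank of
$\nu/\nu^A$, and let $\epsilon_A\in S^{c_A}(\fa^*)$ be the product of the
weights of $A$ on $\nu/\nu^A$. The last two are locally constant on $Y^A$, and
formulas involving them are read one component at a time. Call $f\in H_T^*(Y)$
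{\em small} if
\begin{equation}\label{eq:small}
\deg_A f|_{Y^A}\leq c_A-\dim A\qquad\text{for every subtorus }A\subset T.
\end{equation}
Let $\cW(Y)$ be the space of small classes. The notation $\cW(Y^A)$ refers to
the torus $T/A$ and the bundle $\nu^A$.

For a circle $B$, the {\em residue} of a small class is
$$\partial_Bf=[f|_{Y^B}]_{c_B-1}/\epsilon_B\ \in\ H^*_{T/B}(Y^B)\otimes\fb .$$
Put
$$C^p(Y)=\bigoplus_{\dim A=p}\cW(Y^A)\otimes\det\fa.$$
On the summand of $A$, let $\partial$ be the sum of the residues
$\partial_{B/A}$ over all $B\supset A$ of dimension $p+1$, where
$\det\fa\otimes(\fb/\fa)=\det\fb$ by the wedge product. A component of $Y^A$
contributes nothing if some circle of $T/A$ acts trivially on it and on $\nu^A$.
For this reason the sums will be finite in all the cases we use.

We say that a class of degree $i$ in $\cW(Y^A)$ has {\em level}
$$\ell=2(\rk\nu^A-\dim T/A)-i .$$
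Residues preserve the level.

\begin{lemma}
Residues of small classes are small, and $\partial^2=0$.
\end{lemma}

\begin{proof}
It is enough to start from $f\in\cW(Y)$. Let $B$ be a circle inside a torus
$B'$. Choose coordinates $s_1,s_2,\dots$ on $\fb'$ such that $s_2,s_3,\dots$
vanish on $\fb$. Over $Y^{B'}$, the class $f$ has degree at most
$c_{B'}-\dim B'$ in these coordinates. So its coefficient of $s_1^{c_B-1}$ has
degree at most $(c_{B'}-c_B)-\dim B'/B$. This is condition (\ref{eq:small}) for
$\partial_Bf$.

Now let $\dim B'=2$, let $\xi_1,\xi_2$ be the basis dual to $s_1,s_2$, and put
$g=[f|_{Y^{B'}}]_{c_{B'}-2}$. The rational one-form
$$\frac{g}{\epsilon_{B'}}\,(s_1\,ds_2-s_2\,ds_1)\otimes\xi_1\wedge\xi_2$$
on the projective line $\mathbb P(\fb')$ does not depend on the coordinates. The
exact power of $s_2$ dividing $\epsilon_{B'}$ is $k=c_{B'}-c_B$. If $k\geq1$,
then $s_2^{k-1}$ divides $g$, by (\ref{eq:small}) for $B$. Thus the form has at
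most a simple pole at the point $\fb$, and its residue there is
$\partial_{B'/B}\partial_Bf$. All its poles are rational points, and the
residues add up to zero.
\end{proof}

Let us take $Y$ to be a point, and $\nu$ the representation with a list $V$ of
nonzero weights. We then write $\cW(V)$ and $C(V)$. The next lemma is an
algebraic form of Theorem~\ref{th:HS}, and it is proved, like that theorem, by
deletion and contraction.

\begin{lemma}\label{le:linear}
\begin{enumerate}
\item[(a)] One has
$$\frac1{(1-t^2)^{\dim T}}=\sum_A\frac{t^{2c_A}P(\cW(V^A))}{(1-t^2)^{\dim A}}.$$
\item[(b)] The cohomology of $C(V)$ is concentrated in degree $\dim T-\rk V$.
Its part of level $2m$ has dimension equal to the coefficient of $q^m$ in
$\tau_V(q)$. If $V$ is nonempty, only positive levels occur.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $|V|$. If $V$ is empty, only $A=T$ contributes and
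everything is clear. For $\alpha\in V$, let $V-\alpha$ be the list with $\alpha$
removed. Let $T_\alpha$ be the identity component of $\ker\alpha$, and let
$V/\alpha$ be the list of nonzero restrictions to $T_\alpha$. Multiplication by
$\alpha$ and restriction give a sequence
\begin{equation}\label{eq:DC}
0\to\cW(V-\alpha)\to\cW(V)\to\cW(V/\alpha)\to0 .
\end{equation}
It is left exact, because multiplication by $\alpha$ raises $\deg_A$ by one if
$\alpha|_\fa\neq0$ and preserves it otherwise. A product
$\prod_{\beta\in I}\beta$ is small if $V\setminus I$ spans $\ft^*$. By
induction, such products span the two outer terms. The first map sends them to
products of the same kind, and those for $V/\alpha$ lift to products of the same
kind. Hence (\ref{eq:DC}) is exact and these products span $\cW(V)$.

Use (\ref{eq:DC}) for $V^A$ when $A\subset T_\alpha$, and the equality
$(V-\alpha)^A=V^A$ otherwise. These maps commute with residues, so we obtain an
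exact sequence
\begin{equation}\label{eq:DCC}
0\to C(V-\alpha)\to C(V)\to C(V/\alpha)\to0 .
\end{equation}
The same description shows that the right hand side $R(V)$ of (a) satisfies
$R(V)=t^2R(V-\alpha)+R(V/\alpha)$, and (a) follows.

Only subtori containing the identity component of the kernel of the
representation contribute to $C(V)$. So in (b) we may assume that $V$ spans
$\ft^*$. If $V$ is a nonempty basis, then $C(V)$ is the exterior algebra of
$\ft$, with differential the wedge product with the sum of the dual basis. This
complex is acyclic, and $\tau_V=0$.

Otherwise choose $\alpha$ such that $V-\alpha$ still spans, and let $k$ be the
number of members of $V$ proportional to $\alpha$. In (\ref{eq:DCC}) the first
map preserves the level and the second lowers it by $2(k-1)$. Both outer
complexes have cohomology only in degree $0$. The Tutte recursion reads
$\tau_V=\tau_{V-\alpha}+q^{k-1}\tau_{V/\alpha}$. Finally, if $V/\alpha$ is empty
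then $k\geq2$. All of (b) follows by induction.
\end{proof}

We will also need the argument of Atiyah and Bott \cite{At-Bo}, in a form which
keeps track of degrees.

\begin{lemma}\label{le:AB}
Let a $T$-manifold be partitioned into invariant submanifolds $S_0,\dots,S_m$,
with each $S_0\cup\dots\cup S_i$ open. For $i>0$, suppose that $S_i$ deformation
retracts equivariantly onto a set $Z_i$ fixed by a circle $B_i$. Suppose also
that the normal bundle of $S_i$ is complex of rank $c_i$, and that $B_i$ acts on
it over $Z_i$ with nonzero weights. Then the equivariant Gysin sequences of the
strata are short exact. A class $f$ with $f|_{S_0}=0$ and
$\deg_{B_i}f|_{Z_i}<c_i$ for all $i>0$ is zero.
\end{lemma}

\begin{proof}
The Euler class of the normal bundle has $\deg_{B_i}=c_i$ and an invertible
leading coefficient. So multiplication by it is injective and raises
$\deg_{B_i}$ by $c_i$. This gives the first claim. If $f$ vanishes on
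$S_0\cup\dots\cup S_{i-1}$, then on $S_0\cup\dots\cup S_i$ it is the Gysin image
of a class $g$, and $f|_{Z_i}$ is $g$ times the Euler class. The bound on the
degree forces $g=0$.
\end{proof}

\section{Reductions of the cotangent bundle}

By a {\em face} of $M$ we mean a component $F$ of the fixed set of a subtorus.
Let $A_F$ be the largest subtorus fixing $F$ pointwise, and put
$$c_F=\codim F,\qquad d_F=\dim F-\dim T/A_F,\qquad d=n-r .$$
Since $K$ is simple, $A_M$ is trivial and $d_M=d$. Note that
\begin{equation}\label{eq:dims}
d_F+c_F=d+\dim A_F .
\end{equation}

The components of the fixed sets of subtori in $T^*M$ are the bundles $T^*F$.
From now on $\nu$ is the pullback of $TM$ to $T^*M$. For a compact invariant set
$Y\subset T^*M$ put $Y_F=Y\cap T^*F$, regarded as a $T/A_F$-space. Then
$$C^p(Y)=\bigoplus_{\dim A_F=p}\cW(Y_F)\otimes\det\fa_F .$$

Let $Q=\fg\red T_\C$ and $Q_0=\ft^\perp\red T_\C\subset Q$. Let
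$\rho:T^*M\to Q$ be induced by the projective map $\pi$. Thus $\rho^{-1}(Q_0)$
is the zero level of the holomorphic moment map of $T_\C$. Let
$\Psi:\fg\to\ft^*$ be the quadratic moment map of $T$ for an invariant Hermitian
product. By Kempf and Ness \cite{Ke-Ne}, each fiber of $\fg\to Q$ meets
$\Psi^{-1}(0)$ in a single $T$-orbit, which lies in the closed $T_\C$-orbit. We
write points of $Q$ as $[e]$ with $\Psi(e)=0$, and we put
$$Y(e)=\pi^{-1}(T\cdot e).$$
In particular $Y(0)=M$.

The purpose of this section is to prove:

\begin{theorem}\label{th:sheaf}
There is a complex $\cC^0\to\cC^1\to\dots\to\cC^r$ of semisimple perverse
sheaves on $Q_0$ with the following property. For $[e]\in Q_0$ and $Y=Y(e)$,
applying the functor $\mathcal F\mapsto H^{-\ell}(\mathcal F_{[e]})$ to each
term gives the part of level $\ell$ of $C(Y)$. Moreover,
\begin{equation}\label{eq:count}
P(H_T^*(Y))=\sum_F\frac{t^{2c_F}P(\cW(Y_F))}{(1-t^2)^{\dim A_F}},
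\end{equation}
and a class on $Y$ is small as soon as (\ref{eq:small}) holds for circles.
\end{theorem}

For each face $F$, take the derived direct image of $\Q$ under the map from the
Borel construction of the $T/A_F$-space $T^*F$ to $Q$. Let $\cH_F$ be its
restriction to $Q_0$.

\begin{lemma}\label{le:stalk}
The stalk of $\cH_F$ at $[e]$ has cohomology $H^*_{T/A_F}(Y(e)_F)$.
\end{lemma}

\begin{proof}
The map $\fg\to Q\times\ft^*$ given by the quotient and by $\Psi$ is homogeneous
and its zero fiber is $\{0\}$, so it is proper. Hence $(\rho,\Psi\circ\pi)$ is
proper. Being homogeneous, $|\Psi|^2$ has no critical points outside
$\Psi^{-1}(0)$. Its gradient at $v$ is a constant multiple of $i\Psi(v)\cdot v$,
where we identify $\ft^*$ with $\ft$. The gradient therefore lifts, through the
action of $T_\C$, to a $T$-invariant vector field on $T^*F$ whose flow preserves
$\rho$.

For each $\delta>0$, the downward flow retracts $T^*F$ over $Q$ onto the set
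$|\Psi\circ\pi|\leq\delta$, which is proper over $Q$. By proper base change, the
stalk is the equivariant cohomology of the fiber of this set over $[e]$. As
$\delta\to0$ these compact fibers decrease to $Y(e)_F$, and the lemma follows
from the continuity of cohomology.
\end{proof}

We may take $\lambda$ to be integral, since this does not change the
$T$-manifold $M$. Linearize the action on $T^*M$ by the corresponding line
bundle, shifted by a rational point $\theta\in\ft^*$. Let $\theta_F$ be the
orthogonal projection of $\theta$, for a rational inner product, onto the affine
hull of $\Phi(F)$. This hull is parallel to $\fa_F^\perp$. We choose $\theta$
outside finitely many hyperplanes so that, for all faces $E\subsetneq F$:
\begin{itemize}
\item $\theta_F$ is not in the affine hull of $\Phi(E)$;
\item $\theta_E-\theta_F$ is not orthogonal to any weight of $A_E$ on the normal
bundle of $E$ in $F$.
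\end{itemize}
Let $(T^*F)^{ss}$ be the semistable locus for $\theta_F$. By the first
condition, $T/A_F$ acts on it with finite stabilizers. Its quotient by $T_\C$ is
projective over $Q$. The part $X_F$ of this quotient which lies over $Q_0$ is a
holomorphic symplectic reduction, so it is an orbifold of dimension $2d_F$.

We use the Kirwan--Ness stratification of $T^*M$; see \cite[\S\S12--13]{Ki}, and
\cite[\S2.1]{HL} for varieties projective over an affine one. A stratum is
determined by a vector $\beta$ and a component $T^*F$ of its fixed set. It
consists of the points which flow under $\beta$ to points of $T^*F$ semistable
for $\theta+\beta$. For the stratum to be nonempty we need $\theta+\beta$ in the
affine hull of $\Phi(F)$. As $\beta$ is orthogonal to this hull,
$\beta=\theta_F-\theta$. Conversely, by the second condition, every face $F$ is
a component of the fixed set of $\theta_F-\theta$. So there is one stratum $S_F$
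for each face, and it is an affine bundle over $(T^*F)^{ss}$, with $\rho$
constant on the fibers. The normal weights of $T^*F$ come in opposite pairs,
hence $S_F$ has codimension $c_F$. The same description applies with any face in
place of $M$.

\begin{lemma}\label{le:semismall}
The map $X_F\to Q_0$ is semismall.
\end{lemma}

\begin{proof}
Let $Z$ be the set of pairs $(y,y')$ in $T^*F\times T^*F$ with
$\rho(y)=\rho(y')\in Q_0$. It suffices to show that $Z$ is isotropic for the
difference of the two symplectic forms. Indeed, then $\dim Z\leq2\dim F$, and so
$\dim X_F\times_{Q_0}X_F\leq2d_F$.

By the Hilbert--Mumford criterion and the properness of $\pi$, there are one
parameter subgroups $\xi,\xi'$ of $T_\C$ such that $y_0=\lim_{s\to0}\xi(s)y$ and
$y_0'=\lim_{s\to0}\xi'(s)y'$ exist and $\pi(y_0')=\pi(gy_0)$ for some
$g\in T_\C$. Finitely many $\xi,\xi'$ suffice. So each component of $Z$ is
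dominated by a smooth variety on which $y,y',y_0,y_0',g$ are morphisms and the
limits are locally uniform. For the Liouville form $\vartheta$ of $T^*M$ we have
there
$$y^*\vartheta=y_0^*\vartheta=(gy_0)^*\vartheta=(y_0')^*\vartheta=(y')^*\vartheta.$$
The outer equalities hold because $\vartheta$ is invariant. The second holds
because the moment map of $T_\C$ vanishes at $y_0$. The third holds because
$T^*M\times_\fg T^*M$ is, up to a sign on one factor, the union of the conormal
bundles of the finitely many $G$-orbits in $M\times M$.
\end{proof}

Let $\cP_F$ be the direct image of $\Q_{X_F}[2d_F]$ on $Q_0$. By
Lemma~\ref{le:semismall} and the decomposition theorem \cite{BBD}, it is a
semisimple perverse sheaf.

\begin{proof}[Proof of Theorem~\ref{th:sheaf}]
The Gysin triangles of the strata $S_F$ exhibit $\cH_M$ as an iterated extension
of the complexes
$$\bigoplus_{k\geq0}\cP_F[-2d_F-2c_F-2k]\otimes S^k(\fa_F^*).$$
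By (\ref{eq:dims}), those with $F\neq M$ lie in perverse degrees at least
$2d+2$. Hence $\cH_M$ lies in perverse degrees at least $2d$, and perverse
truncation gives a morphism
$$\iota_M:\cP_M[-2d]\to\cH_M$$
which is a section of the restriction to the semistable locus. In the same way
$\cH_F$ lies in perverse degrees at least $2d_F$, and we have
$\iota_F:\cP_F[-2d_F]\to\cH_F$.

Restriction to $T^*F$ is a morphism
$\cH_M\to\bigoplus_k\cH_F[-2k]\otimes S^k(\fa_F^*)$. Compose it with $\iota_M$.
There are no nonzero morphisms from lower to higher perverse degrees, so the
$k$-th component vanishes when
$$k>d-d_F=c_F-\dim A_F .$$
By Lemma~\ref{le:stalk}, a class $f\in H_T^*(Y)$ in the image of $\iota_M$
therefore satisfies $\deg_{A_F}f|_{Y_F}\leq c_F-\dim A_F$. If $F$ is a component
of $M^A$, then $A\subset A_F$ and $\deg_A\leq\deg_{A_F}$ on $Y_F$. So $f$ is
small.

Now apply Lemma~\ref{le:AB} to the strata $S_F\cap\rho^{-1}(U)$, and pass to the
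limit over neighborhoods $U$ of $[e]$ in $Q$. We find that a class on $Y$ which
satisfies (\ref{eq:small}) for circles is determined by its image in the stalk
of $\cP_M[-2d]$. Since $\iota_M$ is a section with small image, every such class
is in the image of $\iota_M$. This proves the last assertion of the theorem, and
it identifies the stalk cohomology of $\cP_M[-2d]$ with $\cW(Y)$. Likewise the
stalk cohomology of $\cP_F[-2d_F]$ is $\cW(Y_F)$. The short exact Gysin
sequences now give (\ref{eq:count}).

Suppose that $\dim A_F=1$. The component with $k=c_F-1$ of the composite above
factors uniquely through the truncation $\iota_F$. After division by
$\epsilon_{A_F}$ it is a morphism of perverse sheaves
$\cP_M\to\cP_F\otimes\fa_F$, which induces the residue on stalks. Doing the same
for every face in place of $M$, we get morphisms between the sheaves
$$\cC^p=\bigoplus_{\dim A_F=p}\cP_F\otimes\det\fa_F$$
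which induce $\partial$ on all stalks. A morphism of semisimple perverse sheaves
which is zero on all stalk cohomology is zero. So $\cC$ is a complex.
\end{proof}

\section{Description of the stalks}

Fix $[e]\in Q_0$ with $e$ in the image of $\pi$. Let $O=G\cdot e$, let $D$ be
the identity component of the stabilizer $T_e$, and let $\dim_eO^D$ be the
dimension at $e$ of the fixed set of $D$ in $O$.

\begin{theorem}\label{th:local}
The complex $C(Y(e))$ has a finite filtration whose quotients are complexes
$C(V_j)$, for lists $V_j$ of nonzero weights of $D$, with levels raised by
integers $\ell_j$. They have the following properties.
\begin{enumerate}
\item[(a)] If $e\neq0$, every $V_j$ spans $\fd^*$.
\item[(b)] $\ell_j\geq\dim_eO^D-2\dim T/D$.
\item[(c)] If $e=0$, exactly one $j$ has both $V_j$ empty and $\ell_j=0$. If in
addition $T$ is maximal, all $\ell_j$ vanish, and the $V_j$ are the lists $V_w$,
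$w\in W^P$, up to signs and the action of $W$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $N=\pi^{-1}(e)$, so that $Y(e)=T\times_{T_e}N$. Only subtori $A\subset D$
have fixed points in $Y(e)$, and for them
$H^*_{T/A}(Y(e)^A)=H^*_{T_e/A}(N^A)$.

\smallskip
{\em Step 1: cells.} Choose an $\mathfrak{sl}_2$-triple $(e,h,e')$ fixed by
$T_e$, taking it to be zero if $e=0$. Let $S=e+\ker(\operatorname{ad}e')$ be the
Slodowy slice. We recall the standard properties of $\tilde S=\pi^{-1}(S)$; see
\cite[\S3.7]{Ch-Gi} and \cite{Gi}. It is a smooth symplectic subvariety of
$T^*M$, whose normal space at a point of $N$ is $T_eO$. The action $\gamma$ of
$\C^*$ which combines $s^{-h}\in G$ with dilation of the cotangent fibers by
$s^2$ preserves $\tilde S$ and commutes with $T_e$. It contracts $S$ to $e$ and
scales the symplectic form with weight $2$.

Let $\sigma=\gamma^m\xi$, where $\xi$ is a generic cocharacter of $D$ and $m$ is
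large. Then $\sigma$ still contracts $S$, and its fixed points in $\tilde S$ are
fixed by $D$. The projective variety $N$ is the set of points of $\tilde S$
which have a limit under $\sigma(s)$ as $s\to\infty$. By \cite{BB}, it has a
filtration by closed $T_e$-invariant subvarieties $N_i$ with the following
description. The difference $N_i\setminus N_{i-1}$ is an affine bundle over a
smooth projective variety $Z_i$, which is a $T_e$-orbit of components of
$\tilde S^\sigma$. It is equivariantly homeomorphic to the subbundle
$E_i\subset T\tilde S|_{Z_i}$ on which $\sigma$ has negative weights.

\smallskip
{\em Step 2: weights.} The symplectic form has positive weight under $\sigma$,
so $TZ_i\oplus E_i$ is isotropic. For a nonzero weight $\chi$ of $D$, let the
subscript $\pm\chi$ denote the sum of the weight spaces of $\chi$ and $-\chi$.
At a point of $Z_i$ the space $(T\tilde S)_{\pm\chi}$ is symplectic, and
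$T\tilde S\oplus T_eO\cong\nu\oplus\nu^*$ as $D$-modules. Therefore
\begin{equation}\label{eq:half}
\dim\nu_{\pm\chi}-\dim(E_i)_{\pm\chi}\ \geq\ \tfrac12\dim(T_eO)_{\pm\chi}.
\end{equation}
Choose a representative $\chi$ of each pair, and let $V_i$ be the list
containing it with the multiplicity on the left of (\ref{eq:half}).

Suppose that $V_i$ does not span $\fd^*$. By (\ref{eq:half}), some circle in $D$
acts trivially on $T_eO$, hence on $O$, hence on the linear span of $O$. If
$e\neq0$ this span is $\fg$, since $\fg$ is simple, and we have a contradiction.
This will give (a).

\smallskip
{\em Step 3: the filtration.} For $A\subset D$ the varieties $N_i^A$ filter
$N^A$, with differences homeomorphic to $E_i^A$. The compactly supported
equivariant cohomology of these differences is pure, so the long exact sequences
are short exact. By the Thom isomorphism, $H^*_{T_e/A}(N^A)$ is filtered with
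quotients
$$H^*(Z_i)^{T_e}\otimes S((\fd/\fa)^*),$$
shifted in degree by $2\rk E_i^A$. For $B\supset A$, restriction to $N^B$
respects the filtration, and on this quotient it is multiplication by the Euler
class of $E_i^A/E_i^B$.

Refine the filtration by the degree in $H^*(Z_i)$, and choose a homogeneous
basis of $H^*(Z_i)^{T_e}$. The quotients are now copies of $S((\fd/\fa)^*)$,
indexed by pairs $j=(i,z)$ with $z$ a basis element. On them, restriction to
$N^B$ is multiplication by the product of the weights of $E_i^A/E_i^B$. Put
$V_j=V_i$.

It follows from the definition of $V_i$ that the leading term of a small class
is a polynomial in $\cW(V_j^A)$. So we have inclusions
\begin{equation}\label{eq:gr}
\operatorname{gr}\cW(Y(e)^A)\subset\bigoplus_j\cW(V_j^A).
\end{equation}
They commute with residues up to signs. Each pair $\pm\chi$ contributes a fixed
sign to $\partial_{B/A}$ when $\chi$ vanishes on $\fa$ but not on $\fb$. We
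remove these signs by multiplying the summand of $A$ by the product of the signs
of the pairs which vanish on $\fa$.

We claim that (\ref{eq:gr}) is an equality for every $A$. Substitute the
resulting upper bounds for the Poincar\'e series in the right hand side of
(\ref{eq:count}). Along $Z_i$, the number $c_A$ for $\nu$ is the sum of the
corresponding numbers for $E_i$ and for $V_i$. So by Lemma~\ref{le:linear}(a)
the result of the substitution is
$$\sum_{(i,z)}\frac{t^{\deg z+2\rk E_i}}{(1-t^2)^{\dim D}}=P(H^*_{T_e}(N)).$$
This is the left hand side of (\ref{eq:count}), so none of the inclusions is
strict. Thus $\operatorname{gr}C(Y(e))=\bigoplus_jC(V_j)$.

\smallskip
{\em Step 4: levels.} Comparing the definitions of the level on the two sides
gives
$$\ell_j=2\rk\nu^D-2\rk E_i^D-\deg z-2\dim T/D .$$
Since $TZ_i\oplus E_i^D$ is isotropic in the symplectic space $(T\tilde S)^D$,
$$\deg z+2\rk E_i^D\leq\dim(T\tilde S)^D=2\rk\nu^D-\dim_eO^D .$$
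This is (b). If $e=0$, the $Z_i$ are the components of $M^T$, the $V_i$ consist
up to signs of the normal weights which are positive on $\xi$, and
$\ell_j=2\dim Z_i-\deg z$. Only the open cell has $V_i$ empty. When $T$ is
maximal, the $V_i$ are the weights of the Schubert cells for the Borel subgroup
determined by $\xi$. This is (c).
\end{proof}

\section{Proof of the main results}

We first compute the cohomology of $C(M)$.

\begin{lemma}\label{le:vanish}
The group $H^0(C(M))$ has only positive levels, $H^p(C(M))=0$ for $0<p<r$, and
$H^r(C(M))$ is one dimensional of level $0$.
\end{lemma}

\begin{proof}
A complex of semisimple objects is the direct sum of its cohomology and a
contractible complex. So by Theorem~\ref{th:sheaf}, the stalk cohomology of the
perverse sheaf $H^p(\cC)$ at $[e]$ is $H^p(C(Y(e)))$. For $p>0$ and $e\neq0$
this vanishes, by Theorem~\ref{th:local}(a) and Lemma~\ref{le:linear}(b). Hence
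$H^p(\cC)$ is supported at the origin for $p>0$. The stalk of a perverse sheaf
supported at a point lies in degree zero. Therefore $H^p(C(M))$ is of level $0$
for all $p>0$.

For $e=0$ we have $\ell_j\geq0$ by Theorem~\ref{th:local}(b). By
Theorem~\ref{th:local}(c) and Lemma~\ref{le:linear}(b), the cohomology of
$\operatorname{gr}C(M)$ in levels at most $0$ is one dimensional, and it lies in
level $0$ and degree $r$. The same then holds for $C(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:degree}]
Let $F^\circ\subset F$ be the set of points whose stabilizer has identity
component $A_F$. The sets $F^\circ$ form a stratification of $M$, and of each
face, to which Lemma~\ref{le:AB} applies with $B_i$ a generic circle in $A_F$
(compare \cite{Du}). The lemma shows that every restriction
\begin{equation}\label{eq:open}
\cW(F)\to H^*_{T/A_F}(F^\circ)=H^*(F^\circ/T)
\end{equation}
is injective. It also shows that (\ref{eq:count}) for $Y=M$ remains true with
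$H^*(F^\circ/T)$ in place of $\cW(F)$. So every map (\ref{eq:open}) is an
isomorphism.

Filter $M/T$ by the dimension $p$ of the stabilizer. The first page of the
homology spectral sequence is $\bigoplus_FH^{BM}_*(F^\circ/T)$. Orient $T$. An
orientation of $A_F$ then orients the orbifold $F^\circ/T$, which has real
dimension $2d_F+r-p$. Poincar\'e duality and (\ref{eq:open}) identify the first
page with $C(M)$. A class of level $\ell$ in $C^p(M)$ has homological degree
$$k=\ell+r-p .$$

We claim that the first differential is $\partial$, up to a sign depending on
$p$. It is enough to consider the component from $M$ to a face with
$\dim A_F=1$. Let $\nu_F$ be the normal bundle of $F^\circ$. Under Poincar\'e
duality the boundary map is restriction to the sphere bundle $S(\nu_F)/T$,
followed by orbifold integration along the fibers $S^{2c_F-1}/A_F$. By Kalkman's
formula \cite{Kal,Gu-Ka}, this sends $f$ to the coefficient of $u^{-1}$ in the
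expansion at infinity of $f|_F/\operatorname{Euler}(\nu_F)$, where $u$ is the
chosen generator of $H^2_{A_F}(pt;\Z)$. For small $f$ this coefficient is
$\partial_{A_F}f$, as claimed.

The second page is now given by Lemma~\ref{le:vanish}. The class with $p=r$
represents $H_0(M/T)$, and all the rest has $p=0$. So the sequence degenerates,
and restriction to $M^\circ/T$ identifies $\tilde H_k(M/T)$ with the part of
level $k-r$ of $H^0(C(M))$. This part consists of the small classes of degree
$2n-r-k$ whose residues vanish.

Such a class satisfies the bounds of Theorem~\ref{th:degree}. Indeed, if
$A=A_F$ the bound is the vanishing of the residue, and otherwise it follows from
(\ref{eq:small}) for $A_F$. Conversely, a class satisfying these bounds is small
by the last assertion of Theorem~\ref{th:sheaf}, and its residues vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $T$ be maximal. Since $H_T^*(M)$ is even, $\tilde H_k(M/T)$ vanishes unless
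$k=r+2m$, and $m\geq1$ by Lemma~\ref{le:vanish}. Put
$b(q)=\sum_m\dim\tilde H_{r+2m}(M/T)\,q^m$. Take the Euler characteristic of
$C(M)$ in each level. Lemma~\ref{le:vanish}, Theorem~\ref{th:local}(c) and
Lemma~\ref{le:linear}(b) give
$$b(q)+(-1)^r=\sum_{w\in W^P}(-1)^{r-\rk V_w}\tau_{V_w}(q).$$
The term $w=1$ equals $(-1)^r$, and the formula follows.

The space $M/T$ is a finite complex. It is simply connected, because $M$ is
simply connected and $T$ is connected. Choose disjoint invariant open balls
$U_x$ around the fixed points $x$. Collapsing their complement gives a map
$$M/T\longrightarrow\bigvee_x\Sigma\big(S(T_xM)/T\big).$$
We claim that it is injective on reduced homology. If the class corresponding to
$f\in\cW(M)$ is in the kernel, then $f$ vanishes on every $U_x\cap M^\circ$. By
Lemma~\ref{le:AB} applied to $U_x$, we get $f|_x=0$ for all $x$. So $f=0$ by
Theorem~\ref{th:kirwan}.

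The target is a simply connected suspension, hence rationally a wedge of spheres
\cite[Theorem 24.5]{FHT}. The image of $\tilde H_*(M/T)$ projects isomorphically
onto the homology of a suitable subwedge. The resulting map from $M/T$ to this
subwedge is a rational homotopy equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:IH}]
The perverse sheaf $H^0(\cC)$ is a summand of $\cP_M$. It is therefore locally
constant along the orbits of the dilations of $Q_0$, and its hypercohomology is
its stalk cohomology at the origin. Thus
$$\tilde H_k(M/T)\cong\mathbb H^{r-k}(Q_0,H^0(\cC)).$$
It remains to show that $H^0(\cC)=\bigoplus_OIC(X_O,\cL_O)$.

Let $X$ be the support of a simple summand, and let $[e]$ be a general point of
$X$, with $O$ and $D$ as in Theorem~\ref{th:local}. A dense subset of $X$ comes
from points of a component of $O^D$ at which $T/D$ has finite stabilizer and its
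holomorphic moment map vanishes. Since $O^D$ is symplectic,
$$\dim X\leq\dim_eO^D-2\dim T/D\leq\ell_j\qquad\text{for all }j .$$
The summand contributes a class of level $\dim X$ to $H^0(C(Y(e)))$. If $D$ is
nontrivial, all levels in $H^0(C(V_j))$ are positive by
Lemma~\ref{le:linear}(b), so there is no such class. Hence $D$ is trivial and
$\dim X=\dim O-2r$. In other words, $X$ is a component of $X_O$.

Near a general point $[e]$ of any component of $X_O$ we have $H^0(\cC)=\cP_M$.
The summands supported on this component account exactly for the classes of
level $\dim O-2r$ in the stalk. These classes form
$H_T^{2n-\dim O}(Y(e))$, which is the fiber of $\cL_O$.
\end{proof}

\noindent {\bf Remarks.}

\noindent 1. The Betti numbers in type $A$ have a closed generating function.
For a face $F$, let $a_F(q)$ be the polynomial in which $q^m$ counts the classes
of level $2m$ in $\cW(F)$, and put $r_F=\dim T/A_F$. Equation (\ref{eq:count})
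together with Poincar\'e duality on $M$, and Lemma~\ref{le:vanish}, give
respectively
$$\sum_i\dim H^{2i}(M)\,q^i=\sum_F(q-1)^{r_F}a_F,\qquad
1+(-1)^rb=\sum_F(-1)^{r_F}a_F .$$
Consider the orbit of Hermitian matrices whose eigenvalues have multiplicities
$\mathbf k=(k_1,\dots,k_s)$, and let $N=\sum k_i$. A face is given by a
partition of $\{1,\dots,N\}$ into $N-r_F$ blocks and a distribution of the
eigenvalues among the blocks, with no block of size larger than one being
scalar. By (\ref{eq:open}), $a_F$ is a product over the blocks. Applying the
exponential formula to both identities, we obtain
$$\sum_{\mathbf k}b_{\mathbf k}(q)\frac{z^{\mathbf k}}{N!}
=\sum_{\mathbf k}\frac{(-1)^Nz^{\mathbf k}}{N!}
-\Bigg(\sum_{\mathbf k}\binom{N}{\mathbf k}_{\!q}\,
\frac{z^{\mathbf k}}{(q-1)^N\,N!}\Bigg)^{1-q}.$$
The sums run over $\mathbf k\in\Z_{\geq0}^s$, and $b_{\mathbf k}=0$ when the
orbit is a point.

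\noindent 2. The simplicity of $K$ was used only to know that no circle in $T$
acts trivially on $M$ or on a nonzero nilpotent orbit. Theorems~\ref{th:degree}
and~\ref{th:IH} therefore hold for a semisimple group, provided that $T$ maps
with finite kernel to the adjoint group of each simple factor. This covers the
diagonal action of $T$ on a product of coadjoint orbits of $K$.

\end{document}
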